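\documentclass{amsart}
\usepackage{amssymb}

\title{An arithmetic Fatou--Shishikura inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37P30 (Primary) 37P45, 37F46, 11G50 (Secondary)}

\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\M}{\mathsf{M}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\begin{document}
\begin{abstract}
We show that a rational function with $k$ non-repelling cycles of bounded period and nonzero multiplier has $k+1$ critical points of canonical height comparable to its moduli height, unless it is a flexible Latt\`es map or its moduli height is controlled by the heights of those multipliers. This gives a version, for rational functions and for any number of parabolic cycles, of Ingram's answer to a question of Epstein. We deduce it from a general principle, which has an elementary proof in every characteristic: in any algebraic family of marked rational functions, the rigid preperiodic parameters have bounded height. We also prove equidistribution and Andr\'e--Oort theorems for rigid parabolic parameters.
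\end{abstract}

\maketitle

\section{Introduction}

Rigidity theorems in holomorphic dynamics tend to have arithmetic counterparts. By Thurston's theorem, a post-critically finite (PCF) rational function does not move in a family of such functions unless it is a flexible Latt\`es map. Correspondingly, the other PCF maps form a set of bounded height~\cite{bijl}, and the critical height is comparable to a moduli height~\cite{hcrit}, as Silverman had conjectured~\cite{barbados}. Epstein suggested that other rigidity theorems should lead to similar bounds, and Ingram~\cite{ingram} confirmed one instance: polynomials with a parabolic fixed point and only one infinite critical orbit have bounded height. Behind that instance lies the Fatou--Shishikura inequality~\cite{shishikura}, which in Epstein's form~\cite{epstein} says that a rational function with $k$ non-repelling cycles of nonzero multiplier has at least $k$ infinite critical orbit tails. We prove an arithmetic counterpart of this inequality for all $k$ and in all degrees. We do so by showing that \emph{every} rigidity statement about preperiodic marked points implies a height bound.

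Let $\M_d$ be the moduli space of rational functions of degree $d\geq 2$, with an ample Weil height $h\geq 1$, and write $\hat{h}_f$ for the canonical height of $f$. Call $(\lambda_1, \dots, \lambda_k)\in(\Qbar^\times)^k$ \emph{admissible} if there is an absolute value $v$ on $\Qbar$ such that either
\begin{itemize}
\item $v$ is archimedean and $|\lambda_j|_v\leq 1$ for all $j$, or
\item $v$ is $p$-adic for some $p>d$, and $|\lambda_j|_v<1$ for all $j$.
\end{itemize}
Any tuple of roots of unity is admissible, as is the empty tuple. Say that points $a$ and $b$ are \emph{$n$-related} under $f$ if $f^i(a)=f^j(b)$ for some $i, j\geq 0$ with $\min\{i, j\}\leq n$. Points which are not $n$-related are distinct, and neither lies in the forward orbit of the other.

\begin{Theorem}\label{th:main}
Given $d\geq 2$ and $n\geq 1$, there are constants $\epsilon>0$, $A$, and $B$ with the following property. Suppose that $f\in\M_d(\Qbar)$ is not a flexible Latt\`es map, and has $k\geq 0$ distinct cycles of period at most $n$ whose multipliers form an admissible tuple $(\lambda_1, \dots, \lambda_k)$. Then either
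\[h(f)\leq A\bigl(h(\lambda_1)+\cdots+h(\lambda_k)\bigr)+B,\]
or $f$ has critical points $c_1, \dots, c_{k+1}$, no two of them $n$-related, with
\[\min\{\hat{h}_f(c_1), \dots, \hat{h}_f(c_{k+1})\}>\epsilon h(f).\]
\end{Theorem}

Roots of unity have height zero, so we obtain the following. It places no restriction on the orders of the multipliers, or on the lengths of the finite critical orbits.

\begin{Corollary}\label{cor:main}
Fix $d\geq 2$ and $n\geq 1$. Apart from the flexible Latt\`es maps, the $f\in\M_d(\Qbar)$ having at least as many parabolic cycles of period at most $n$ as critical points with infinite orbit form a set of bounded height. In particular, only finitely many of them have any given degree over $\mathbb{Q}$.
\end{Corollary}

The case $k=0$ of Theorem~\ref{th:main} is the main result of~\cite{hcrit}. For $k=1$, Ingram~\cite{ingram} treats polynomials, and also fixed points of quadratic rational functions (see also~\cite{dwy}). He phrases his results in terms of the depleted critical height $\hat{h}^{(k)}_{\mathrm{crit}}$, the sum of the canonical heights of the critical points with the $k$ largest terms left out, and expects that $\hat{h}^{(1)}_{\mathrm{crit}}\asymp h$ on the locus $\Per_n(\lambda)\subseteq\M_d$ of maps with an $n$-cycle of multiplier $\lambda\neq 0$, away from the flexible Latt\`es maps. Theorem~\ref{th:main} gives
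\[\hat{h}^{(k)}_{\mathrm{crit}}\asymp h\]
on every locus defined by $k$ distinct cycles with given periods and admissible multipliers. Some condition on the multipliers is needed, as Newton maps show (Remark~\ref{rem:newton}).

We now state the general principle. Let $K$ be a number field, or the function field of a curve over a field of any characteristic. Let $X/\Kbar$ be a quasi-projective variety, and let $h_X$ be the Weil height for some projective embedding. A \emph{marked family} $(f, a)$ on $X$ consists of a morphism $f$ from $X$ to the space $\Rat_d$ of rational functions of some degree $d\geq 2$, and a morphism $a:X\to\PP^1$. We say that $a$ is \emph{preperiodic on} an irreducible subvariety $V$ if $f^p(a)=f^q(a)$ identically on $V$ for some $p>q$. Curves are irreducible and locally closed, and $a$ is \emph{passive on} a curve $C$ if the maps $f^m(a):C\to\PP^1$ have bounded degree. By a theorem of Baker~\cite{baker2}, passive means the same as preperiodic when $f$ is not isotrivial on $C$.

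\begin{Theorem}\label{th:rigid}
Let $(f_1, a_1), \dots, (f_m, a_m)$ be marked families on $X$, of any degrees, and let $\phi:X\to\AA^s$ be a morphism. There are constants $A$ and $B$ such that
\begin{equation}\label{eq:rigid}
h_X(x)\leq A\Bigl(h(\phi(x))+\sum_{i=1}^m\hat{h}_{f_{i, x}}(a_i(x))\Bigr)+B
\end{equation}
for every $x\in X(\Kbar)$ satisfying one of the following conditions:
\begin{enumerate}
\item[(a)] every $a_i(x)$ is preperiodic, and the fibre $\phi^{-1}(\phi(x))$ contains no curve through $x$ on which every $a_i$ is preperiodic;
\item[(b)] the fibre $\phi^{-1}(\phi(x))$ contains no curve on which every $a_i$ is passive.
\end{enumerate}
\end{Theorem}

With $\phi$ constant, case (a) says that rigid preperiodic parameters have bounded height, with no hypothesis on the families and no exceptional subvariety. When $X$ is a curve this follows from the specialization theorem of Call and Silverman~\cite[Theorem~4.1]{cs}. That theorem also shows that~\eqref{eq:rigid} fails on any fibre containing a curve as in (b). So case (b) is a necessary and sufficient condition for the inequality to hold on a whole fibre.

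The proof of Theorem~\ref{th:rigid} makes no local estimates at the places of $K$. Rigidity lets us cut a subvariety of $X$ down to a point, making one new marked point preperiodic along each successive hypersurface. We regard such a hypersurface as a place, of very large degree, of a one-variable function field. A determinant introduced by Baker~\cite{baker1} shows that a wandering point with preperiodic reduction at such a place has large canonical height. By induction, the iterates of the marked points define maps to $(\PP^1)^r$ whose degrees grow as fast as B\'ezout's theorem allows, and an elimination argument turns this growth into~\eqref{eq:rigid}.

The last step follows the method of Habegger~\cite{habegger}, and height inequalities of this kind are known under a non-degeneracy hypothesis by work of Gauthier and Vigny~\cite{gv} and Yuan and Zhang~\cite{yz}. Over $\CC$, non-degeneracy is usually verified by making marked points land on \emph{repelling} cycles, following Buff and Epstein~\cite{be}, as in the work of DeMarco, Mavraki, and Ye~\cite{dmy}. Ji and Xie~\cite{jx} have recently characterized non-degeneracy for non-exceptional complex families of a common degree, also by an induction over preperiodicity hypersurfaces. In that setting their criterion offers another route to our Lemma~\ref{lem:height}. The argument here is algebraic, and allows any landing cycles, any maps, and any characteristic.

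Our last result says that the maps of Corollary~\ref{cor:main} behave like special points. Fix $\Qbar\subseteq\CC$ and $1\leq k\leq 2d-2$. Let $X/\Qbar$ be smooth, irreducible, and quasi-projective, with a family $f:X\to\Rat_d$ inducing a quasi-finite map to $\M_d$. Suppose that the critical points $c_1, \dots, c_{2d-2}$ are marked on $X$. Suppose also that $k$ cycles are marked, which have constant periods and, at every parameter, are distinct with nonzero multipliers $\lambda=(\lambda_1, \dots, \lambda_k)$. Call $x\in X$ a \emph{cusp} if the marked cycles are parabolic and $c_{k+1}, \dots, c_{2d-2}$ are preperiodic at $x$. The cusps in $X(\Qbar)$ are the zeros of
\[h_{\mathrm{cusp}}(x)=\sum_{j\leq k}h(\lambda_j(x))+\sum_{i>k}\hat{h}_{f_x}(c_i(x)).\]
Let $Y$ be the Zariski closure of $\lambda(X)$ in $\Gm^k$. Let $\rho$ be the dimension of the Zariski closure of the orbit of $(c_{k+1}, \dots, c_{2d-2})$ under $f\times\cdots\times f$ on the generic fibre, and let $T_i$ be the bifurcation current of $c_i$.

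\begin{Theorem}\label{th:cusp}
The following are equivalent:
\begin{enumerate}
\item the cusps are Zariski dense in $X$;
\item for every $\eta>0$, the points with $h_{\mathrm{cusp}}<\eta$ are Zariski dense in $X$;
\item $Y$ is a torsion coset and $\rho\leq\dim X-\dim Y$.
\end{enumerate}
When they hold, the Galois orbits of any generic sequence with $h_{\mathrm{cusp}}\to 0$ equidistribute in $X(\CC)$ with respect to the probability measure proportional to
\[\mu=\Bigl(\sum_{j\leq k}dd^c\log^+|\lambda_j|+\sum_{i>k}T_i\Bigr)^{\dim X}.\]
\end{Theorem}

Here Galois orbits are taken over a number field over which the data are defined, and a sequence is \emph{generic} if each proper subvariety contains only finitely many of its terms. Theorem~\ref{th:cusp} is a parabolic analogue of the dynamical Andr\'e--Oort conjecture of Baker and DeMarco~\cite{bd}, proved in~\cite{jx}. It relies on that preprint, while our other results do not.

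The constants in Theorem~\ref{th:main} depend on $n$, and we are not able to remove this dependence. Nor do we exclude a collision $f^i(c)=f^j(c')$ with both $i$ and $j$ large, a problem closely related to the bounded height conjecture of~\cite{dgknty}. For polynomials with $k=1$, Ingram's theorem does exclude such collisions, and it applies to every nonzero multiplier.

Section~\ref{sec:function} contains two lemmas about function fields, from which we derive Theorem~\ref{th:rigid} in Section~\ref{sec:rigid}. We prove Theorem~\ref{th:main} in Section~\ref{sec:main}, and Theorem~\ref{th:cusp} in Section~\ref{sec:cusp}.

\section{Inequalities over function fields}\label{sec:function}

Let $E$ be any field, and let $L/E$ be a finitely generated extension of transcendence degree one. For a place $v$ of $L/E$, let $\deg v$ be the degree of its residue field over $E$, and set $\log|g|_v=-\deg(v)\ord_v(g)$. These absolute values satisfy the product formula. We write $\|\cdot\|_v$ for the maximum norm and $h_L$ for the resulting height. For $g\in L$ we have $h_L(g)=[L:E(g)]$ if $g$ is transcendental over $E$, and $h_L(g)=0$ otherwise.

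For $f\in L(z)$ of degree $d\geq 2$, let $h_L(f)$ be the height of its point of coefficients in $\PP^{2d+1}$. The usual resultant estimate gives $|h_L(f(z))-dh_L(z)|\leq(2d-1)h_L(f)$, and so the canonical height over $L$ satisfies
\begin{equation}\label{eq:diff}
|\hat{h}_f(z)-h_L(z)|\leq 3h_L(f)\qquad\text{for all }z\in\PP^1(L).
\end{equation}

The point of the next lemma is that the coefficient of $h_L(f)$ can be made as small as we like, uniformly in $L$.

\begin{Lemma}\label{lem:baker}
Suppose that $a\in\PP^1(L)$ is not preperiodic for $f$, that $f$ has good reduction at the place $w$, and that the reduction of $a$ at $w$ has an orbit of at most $M$ points. Then for any power $N=d^t\geq 2M$,
\[\deg w\leq 4Md^N\hat{h}_f(a)+\frac{12Mdt}{N}h_L(f).\]
\end{Lemma}

\begin{proof}
Choose a homogeneous lift $F=(F_0, F_1)$ of $f$ with $w$-integral coefficients and resultant a $w$-adic unit, and write $F^j=(F_0^{(j)}, F_1^{(j)})$ for its iterates. As in~\cite{baker1}, consider the $N$ forms
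\[B_{\mathbf{e}}=\prod_{j=0}^{t-1}\bigl(F_0^{(j)}\bigr)^{e_j}\bigl(F_1^{(j)}\bigr)^{d-1-e_j},\qquad \mathbf{e}\in\{0, \dots, d-1\}^t,\]
each of degree $N-1$. Let $S_m$ be the space of binary forms of degree $m$ over $L$. Since the resultant is nonzero, $S_m=F_0S_{m-d}+F_1S_{m-d}$ for $m\geq 2d-1$. Applying this repeatedly, we see that $S_{dm-1}$ is spanned by the products $G\cdot(H\circ F)$ with $G\in S_{d-1}$ and $H\in S_{m-1}$. By induction on $t$ the $B_{\mathbf{e}}$ span $S_{N-1}$, and so they form a basis of it.

For $0\leq i<N$, choose a lift $Z_i\in L^2$ of $f^i(a)$ with $\|Z_i\|_w=1$. By Vandermonde's identity,
\[\Theta=\det\bigl(B_{\mathbf{e}}(Z_i)\bigr)=\gamma\prod_{i<l}Z_i\wedge Z_l,\]
where $\pm\gamma$ is the determinant of the matrix of coefficients of the $B_{\mathbf{e}}$. Thus $\gamma$ is nonzero and $w$-integral, and $\Theta\neq 0$ because $a$ is not preperiodic. At every place $v$, the ultrametric inequality gives
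\begin{equation}\label{eq:det}
\log|\Theta|_v\leq(d-1)\sum_{i<N}\sum_{j<t}\log\|F^j(Z_i)\|_v.
\end{equation}
At $w$ the right side is zero, and we can do better. The $N$ points $f^i(a)$ lie in at most $M$ residue classes, so the number of congruent pairs is at least $\frac{N}{2}(\frac{N}{M}-1)\geq N^2/4M$. Hence $\log|\Theta|_w\leq-(N^2/4M)\deg w$. Using this at $w$ and~\eqref{eq:det} elsewhere, we obtain from the product formula and~\eqref{eq:diff} that
\[\frac{N^2}{4M}\deg w\leq(d-1)\sum_{i<N}\sum_{j<t}h_L(f^{i+j}(a))\leq Nd^N\hat{h}_f(a)+3dNt\,h_L(f).\qedhere\]
\end{proof}

We also need a source of preperiodic specializations. Over $\CC$ one would use Montel's theorem, but a pigeonhole argument works in general.

\begin{Lemma}\label{lem:exists}
Let $(f, a)$ be a marked family on a curve $C$ over an algebraically closed field. If $a$ is not passive on $C$, then $a(x)$ is preperiodic for some $x\in C$.
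\end{Lemma}

\begin{proof}
Let $\widetilde{C}$ be the smooth projective model of $C$, and let $S$ be the finite set of its points which do not lie over $C$. The maps $b_p=f^p(a):\widetilde{C}\to\PP^1$ have unbounded degree, and so are distinct. For $p\neq q$, let $m_v(p, q)$ be the order of contact of $b_p$ and $b_q$ at $v\in\widetilde{C}$. Then
\[\sum_v m_v(p, q)=\deg b_p+\deg b_q,\qquad m_v(q, q')\geq\min\{m_v(p, q), m_v(p, q')\}.\]
If the lemma fails, then every $m_v(p, q)$ vanishes for $v\notin S$, and in particular $s=|S|>0$. Let $p>s$. For each $0\leq q\leq s$ there is a $v\in S$ with $m_v(p, q)\geq\deg(b_p)/s$, and two values $q\neq q'$ share the same $v$. It follows that $\deg b_p\leq s(\deg b_q+\deg b_{q'})$, which is bounded independently of $p$. This is a contradiction.
\end{proof}

\section{The proof of Theorem~\ref{th:rigid}}\label{sec:rigid}

Let $V/\Kbar$ be an irreducible quasi-projective variety of dimension $r$. A \emph{chain} on $V$ is a sequence of irreducible closed subvarieties
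\[V_0\subset V_1\subset\cdots\subset V_r=V,\qquad\dim V_j=j,\]
together with marked families $(g_1, b_1), \dots, (g_r, b_r)$ on $V$, such that $b_j$ is preperiodic on $V_{j-1}$ but not on $V_j$.

Fix a chain, and let $d_j=\deg g_j$. For a large real number $T$, choose integers $m_j$ with $T\leq d_j^{m_j}<d_jT$, and put
\[y_j=g_j^{m_j}(b_j):V\to\PP^1.\]
At most one iterate of $b_j$ is identically $\infty$ on $V_j$. So for large $T$ we may regard $y_j$ as a rational function on each of $V_j, \dots, V_r$. In this section, implied constants do not depend on $T$ unless this is indicated.

\begin{Lemma}\label{lem:degree}
For all large $T$, the functions $y_1, \dots, y_r$ are algebraically independent on $V$, and
\[[\Kbar(V):\Kbar(y_1, \dots, y_r)]\gg T^r.\]
\end{Lemma}

\begin{proof}
We begin with an upper bound. On $V_j$, each of $y_1, \dots, y_j$ is a ratio of forms of degree $O(T)$ in the projective coordinates. Fix $u\in\Kbar(V_j)$, and let $\mathbf{y}'$ consist of all but one of $y_1, \dots, y_j$. If $\mathbf{y}'$ and $u$ are algebraically independent on $V_j$, then B\'ezout's theorem, applied to the generic fibre of $(\mathbf{y}', u)$, gives
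\begin{equation}\label{eq:bezout}
[\Kbar(V_j):\Kbar(\mathbf{y}', u)]\ll T^{j-1}.
\end{equation}

We now prove the lemma for $V_j$ by induction on $j$, the case $j=0$ being trivial. By the inductive hypothesis, $y_1, \dots, y_{j-1}$ are algebraically independent on $V_{j-1}$, and hence on $V_j$. Set
\[L=\Kbar(V_j),\qquad E=\Kbar(y_1, \dots, y_{j-1}),\]
so that $L/E$ has transcendence degree one. Applying~\eqref{eq:bezout} to the ratios of the coefficients of $g_j$, we find that $h_L(g_j)\leq C_1T^{j-1}$ for some $C_1$ independent of $T$.

Let $\mathcal{O}\subset L$ be the local ring of $V_j$ at the generic point of $V_{j-1}$. A nonzero polynomial in $y_1, \dots, y_{j-1}$ does not vanish on $V_{j-1}$, so $E\subseteq\mathcal{O}$. A valuation ring of $L$ dominating $\mathcal{O}$ therefore defines a place $w$ of $L/E$, whose residue field contains $\Kbar(V_{j-1})$. By the inductive hypothesis,
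\[\deg w\geq[\Kbar(V_{j-1}):\Kbar(y_1, \dots, y_{j-1})]\geq C_2T^{j-1}\]
for some $C_2>0$ independent of $T$. Since $g_j$ is a morphism to $\Rat_{d_j}$, it has good reduction at $w$. The reduction of $b_j$ at $w$ is its restriction to $V_{j-1}$, which has a finite orbit, of size $M$ say, while $b_j\in\PP^1(L)$ is not preperiodic.

Choose $N=d_j^t\geq 2M$, independently of $T$, so large that $12Md_jtC_1/N\leq C_2/2$. Lemma~\ref{lem:baker} then shows that $\hat{h}_{g_j}(b_j)\gg T^{j-1}$, this canonical height being computed over $L/E$. By~\eqref{eq:diff},
\[h_L(y_j)\geq T\hat{h}_{g_j}(b_j)-3C_1T^{j-1}\gg T^j\]
once $T$ is large. So $y_j$ is transcendental over $E$, and $[L:E(y_j)]=h_L(y_j)\gg T^j$.
\end{proof}

\begin{Lemma}\label{lem:height}
There are constants $A$ and $B$ such that, for all $x$ in a dense open subset of $V$,
\[h_V(x)\leq A\sum_{j=1}^r\hat{h}_{g_{j, x}}(b_j(x))+B.\]
\end{Lemma}

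\begin{proof}
We may assume $r\geq 1$. Fix a nonzero $u\in\Kbar(V)$, and take $T$ large. Let $Q(Y_1, \dots, Y_r, U)$ be the irreducible polynomial with $Q(\mathbf{y}, u)=0$, where $\mathbf{y}=(y_1, \dots, y_r)$, and put
\[\Delta=\deg_UQ\geq 1,\qquad\delta=\max_j\deg_{Y_j}Q,\qquad e=[\Kbar(V):\Kbar(\mathbf{y}, u)].\]
Then $e\Delta=[\Kbar(V):\Kbar(\mathbf{y})]\gg T^r$ by Lemma~\ref{lem:degree}. If $Y_j$ occurs in $Q$, then $u$ and the $y_i$ with $i\neq j$ are algebraically independent, and $e\deg_{Y_j}Q\ll T^{r-1}$ by~\eqref{eq:bezout}. Hence $\delta/\Delta\ll 1/T$.

Let $N=2r\delta+1$, and let $R_\ell\subseteq\Kbar(V)$ be the span of the monomials $\mathbf{y}^{\alpha}u^\beta$ with all $\alpha_j<N$ and $\beta<\ell$. The monomials spanning $R_\Delta$ are linearly independent, so $\dim R_\Delta=\Delta N^r$. The multiples of $Q$ give $2\Delta(N-\delta)^r$ independent relations among the monomials spanning $R_{3\Delta}$, so
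\[\dim R_{3\Delta}\leq 3\Delta N^r-2\Delta(N-\delta)^r\leq\Delta N^r+2\Delta r\delta N^{r-1}<2\Delta N^r.\]
The subspaces $R_\Delta$ and $u^{2\Delta}R_\Delta$ of $R_{3\Delta}$ must then meet nontrivially. That is, $u^{2\Delta}=G/H$ for some nonzero $G, H\in R_\Delta$. Wherever $u$ and the $y_j$ are regular and $H\neq 0$, this gives
\[2\Delta h(u(x))\leq 2r\delta\sum_jh(y_j(x))+\Delta h(u(x))+O_T(1),\]
and so
\begin{equation}\label{eq:u}
h(u(x))\ll\frac{1}{T}\sum_jh(y_j(x))+O_T(1).
\end{equation}

By~\cite[Theorem~3.1]{cs}, we have $|\hat{h}_{g_{j, x}}-h|\ll h_V(x)+1$ on $\PP^1(\Kbar)$. Therefore
\[h(y_j(x))\leq d_jT\,\hat{h}_{g_{j, x}}(b_j(x))+O(h_V(x)+1).\]
Insert this in~\eqref{eq:u}, and sum over the nonzero coordinates $u$ of an affine chart meeting $V$. On a dense open set we obtain
\[h_V(x)\leq C_3\sum_j\hat{h}_{g_{j, x}}(b_j(x))+\frac{C_4}{T}h_V(x)+O_T(1),\]
with $C_3$ and $C_4$ independent of $T$. It remains to fix a large $T\geq 2C_4$.
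\end{proof}

We return to the setting of Theorem~\ref{th:rigid}, writing $\phi=(\phi_1, \dots, \phi_s)$.

\begin{Lemma}\label{lem:chain}
Suppose that $x$ satisfies condition \textup{(a)} or \textup{(b)}, and let $V\subseteq X$ be an irreducible closed subvariety containing $x$. Then $V$ carries a chain in which, for each $j$, one of the following holds:
\begin{itemize}
\item $(g_j, b_j)$ is one of the $(f_i, a_i)$;
\item $(g_j, b_j)=(z^2, \phi_l-\phi_l(x))$ for some $l$, and $b_j$ vanishes on $V_{j-1}$ and is non-constant on $V_j$.
\end{itemize}
\end{Lemma}

\begin{proof}
We construct the chain downwards from $V_r=V$. As long as some $\phi_l$ is non-constant on $V_j$, we let $V_{j-1}$ be a component through $x$ of the locus $\phi_l=\phi_l(x)$ in $V_j$. A non-constant function is not preperiodic for $z^2$, so this is a step of the second kind. We arrive at a $V_j$ which contains $x$ and lies in the fibre of $\phi$. If $j=0$ we are done, so suppose that $j\geq 1$.

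In case (a), $V_j$ contains a curve through $x$, and so some $a_i$ is not preperiodic on $V_j$. Choose $p>q$ such that $f_i^p(a_i)=f_i^q(a_i)$ holds at $x$. This equation defines a Cartier divisor on $V_j$, and we let $V_{j-1}$ be a component of it through $x$. We then repeat.

In case (b), choose any curve $C\subseteq V_j$. Some $a_i$ is not passive on $C$, and so is not preperiodic on $V_j$. By Lemma~\ref{lem:exists}, some equation $f_i^p(a_i)=f_i^q(a_i)$ defines a non-empty Cartier divisor on $V_j$. We let $V_{j-1}$ be any of its components, and repeat.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rigid}]
Let $\Sigma$ be the set of points satisfying (a) or (b). We show by Noetherian induction that, for every closed $V\subseteq X$, an inequality~\eqref{eq:rigid} holds on $\Sigma\cap V$. We may assume that $V$ is irreducible and contains a point $x_0\in\Sigma$. Apply Lemma~\ref{lem:height} to the chain which Lemma~\ref{lem:chain} associates to $x_0$. Since
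\[\hat{h}_{z^2}(\phi_l(x)-\phi_l(x_0))\leq h(\phi(x))+O(1),\]
we obtain~\eqref{eq:rigid} at all points of a dense open subset of $V$. The inductive hypothesis takes care of the points of $\Sigma$ in the complement.
\end{proof}

\section{The proof of Theorem~\ref{th:main}}\label{sec:main}

An \emph{infinite tail} of $f$ is a grand orbit containing a critical point which is not preperiodic. We use three known results.
\begin{itemize}
\item Over $\CC$, the number of cycles whose multiplier $\kappa$ satisfies $0<|\kappa|\leq 1$ is at most the number of infinite tails~\cite[Theorem~1]{epstein}.
\item Over $\CC_p$ with $p>d$, every cycle with $0<|\kappa|<1$ attracts a critical point with infinite orbit, by~\cite[Theorem~4.1]{bijl} applied to an iterate. So the number of such cycles is again at most the number of infinite tails.
\item An algebraic family over $\CC$ in which all multipliers are constant is isotrivial or consists of flexible Latt\`es maps~\cite[Corollary~2.3]{mcmullen}.
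\end{itemize}
Together they give the rigidity that we need.

\begin{Lemma}\label{lem:rigidity}
Let $f$ be a family over a curve $C/\Qbar$. Suppose that every member has $k$ distinct cycles whose multipliers form a fixed admissible tuple, and at most $k$ infinite tails. Then $f$ is isotrivial or a flexible Latt\`es family.
\end{Lemma}

\begin{proof}
Let $(\lambda_1, \dots, \lambda_k)$ be the tuple, and let $v$ be an absolute value witnessing its admissibility. By the first two results above, for $t\in C(\Qbar)$ every cycle of $f_t$ with $0<|\kappa|_v<1$ is one of the $k$ given cycles.

Consider a periodic point of the generic fibre, of period $m$. Its multiplier $\kappa$ is a function on a finite cover of $C$, and each value of $\kappa$ is a power, with exponent at most $m$, of the multiplier of a cycle of some $f_t$. So $\kappa$ takes only finitely many values in the infinite set $\{z\in\Qbar:0<|z|_v<1\}$. A non-constant function on a curve omits only finitely many values, and so $\kappa$ is constant. The third result now applies.
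\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose that the theorem fails. Then for each $\nu\geq 1$ there is an $f_\nu$ satisfying the hypotheses, with multipliers $\lambda_{j, \nu}$, such that
\begin{equation}\label{eq:large}
h(f_\nu)>\nu\Bigl(1+\sum_jh(\lambda_{j, \nu})\Bigr),
\end{equation}
and such that among any $k+1$ critical points of canonical height greater than $h(f_\nu)/\nu$, two are $n$-related. Admissibility forces $k\leq 2d-2$. Passing to a subsequence, we may assume that $k$ and the periods $n_1, \dots, n_k$ do not depend on $\nu$.

List the critical points of $f_\nu$ with multiplicity as $c_{1, \nu}, \dots, c_{2d-2, \nu}$. Their canonical heights are $O(h(f_\nu))$ by~\cite[Theorem~6.31]{barbados}, so we may assume that
\[\hat{h}_{f_\nu}(c_{i, \nu})/h(f_\nu)\longrightarrow\theta_i\in[0, \infty)\]
for each $i$. Let $J=\{i:\theta_i>0\}$. Choose a maximal subset $J_0\subseteq J$ such that no two of the $c_{i, \nu}$ with $i\in J_0$ are $n$-related. For large $\nu$ we have $|J_0|\leq k$. By maximality, each $i\in J\setminus J_0$ satisfies a relation
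\begin{equation}\label{eq:relation}
f_\nu^p(c_{i, \nu})=f_\nu^q(c_{l, \nu}),\qquad l\in J_0,\quad\min\{p, q\}\leq n.
\end{equation}
Taking canonical heights shows that $d^{p-q}$ is close to $\theta_l/\theta_i$. So $p-q$ is bounded, and hence so are $p$ and $q$. Passing to a further subsequence, we may assume that $J_0$ and the triples $(l, p, q)$ do not depend on $\nu$.

The flexible Latt\`es locus is closed in $\M_d$. Choose finitely many locally closed subvarieties of $\Rat_d$ which map quasi-finitely to $\M_d$, and whose images together make up the complement of this locus. Let $X$ parametrize a map in their disjoint union together with
\begin{itemize}
\item points of exact periods $n_1, \dots, n_k$, lying in distinct cycles, and
\item a list $c_1, \dots, c_{2d-2}$ of the critical points satisfying the relations~\eqref{eq:relation}.
\end{itemize}
Then $X$ is quasi-projective and quasi-finite over $\M_d$. Each $f_\nu$ gives a point $x_\nu\in X(\Qbar)$, and $h(f_\nu)\ll h_X(x_\nu)+1$. Let $\phi:X\to\AA^k$ record the multipliers of the marked cycles.

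We claim that $x_\nu$ satisfies condition (b) of Theorem~\ref{th:rigid} for the marked points $c_i$ with $i\notin J$. Suppose that these are all passive on a curve $C$ in the fibre of $\phi$ through $x_\nu$. The family is not isotrivial on $C$, so they are all preperiodic on $C$ by~\cite{baker2}. In view of~\eqref{eq:relation}, every member of the family over $C$ then has at most $|J_0|\leq k$ infinite tails. This contradicts Lemma~\ref{lem:rigidity}, and proves the claim.

Theorem~\ref{th:rigid} now gives
\[h(f_\nu)\ll 1+\sum_jh(\lambda_{j, \nu})+\sum_{i\notin J}\hat{h}_{f_\nu}(c_{i, \nu}).\]
By~\eqref{eq:large} and the definition of $J$, the right side is $o(h(f_\nu))$, a contradiction.
\end{proof}

\begin{Remark}\label{rem:newton}
The Newton maps of the cubics $z^3+tz+1$ with distinct roots form a non-isotrivial family of degree $3$. Three of their four critical points are fixed, and the fixed point at $\infty$ has multiplier $3/2$. So Theorem~\ref{th:main} fails without admissibility. Since $|3/2|_3<1$, it also fails if the condition $p>d$ is dropped.

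For arbitrary multipliers, Theorem~\ref{th:rigid} still decides the matter. On the locus of maps with $k$ distinct cycles of given periods and multipliers, we have $\hat{h}^{(k)}_{\mathrm{crit}}\asymp h$ if and only if there is no curve in that locus along which all but $k$ of the critical points, listed with multiplicity, are preperiodic.
\end{Remark}

\section{The distribution of cusps}\label{sec:cusp}

We use the notation of Theorem~\ref{th:cusp}, and put $r=\dim X$, $s=\dim Y$, and $e=r-s$. The theorem is trivial if $r=0$, so assume that $r\geq 1$. The bifurcation current of a marked point $a$ is $\lim d^{-m}f^m(a)^*\omega$, where $\omega$ is the Fubini--Study form of mass one. It has continuous local potentials, and its support is the \emph{activity locus}, where the iterates of $a$ fail to form a normal family. In particular $\mu$ gives no mass to proper subvarieties, and we are free to replace $X$ by a dense open subset. After doing so and reordering the cycles, we assume that $\lambda:X\to Y$ and $(\lambda_1, \dots, \lambda_s):X\to\Gm^s$ are smooth.

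We will need the following consequences of the results of Ji and Xie~\cite[Theorems~1.3 and~1.4]{jx}. Let $S$ be a smooth irreducible complex quasi-projective variety of positive dimension, with a family which is quasi-finite over $\M_d$ and whose generic fibre is not PCF. Let $a_1, \dots, a_m$ be marked points, and let $\rho_S$ be the dimension of the Zariski closure of the orbit of $(a_1, \dots, a_m)$ on the generic fibre.
\begin{enumerate}
\item[(JX1)] If $\rho_S=m\leq\dim S$, then the wedge product of the bifurcation currents of the $a_i$ is nonzero.
\item[(JX2)] The parameters at which every $a_i$ is preperiodic are Zariski dense if and only if $\rho_S\leq\dim S$. Over $\Qbar$, this is also equivalent to the Zariski density, for every $\eta>0$, of the parameters with $\sum\hat{h}(a_i)<\eta$.
\end{enumerate}
For $I\subseteq\{k+1, \dots, 2d-2\}$ and $D\geq 1$, let $Z_{I, D}\subseteq X$ be the set of parameters at which the orbit of $(c_i)_{i\in I}$ lies on a hypersurface of multidegree $(D, \dots, D)$. It is defined by the vanishing of determinants, and so is closed and defined over $\Qbar$. The orbit is Zariski dense over the generic point of an irreducible $S\subseteq X_\CC$ exactly when $S$ lies in none of the $Z_{I, D}$. In particular, the dimension of the orbit closure cannot increase on restriction to a subvariety.

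\begin{Lemma}\label{lem:equi}
Suppose that \textup{(2)} holds. Then $Y$ is a torsion coset, $\mu\neq 0$, and the equidistribution statement of Theorem~\ref{th:cusp} holds. Moreover, $\mu$ is supported on $\{|\lambda_1|=\cdots=|\lambda_k|=1\}$.
\end{Lemma}

\begin{proof}
Points of arbitrarily small height are Zariski dense in $Y$, so $Y$ is a torsion coset by Zhang's theorem~\cite{zhang}. Choose $x\in X(\Qbar)$ with $\lambda(x)$ a torsion point. By Lemma~\ref{lem:rigidity} and~\cite{baker2}, the point $x$ satisfies condition (b) of Theorem~\ref{th:rigid} for $\phi=\lambda$ and the marked points $c_i$ with $i>k$. Lemma~\ref{lem:chain} gives a chain on $X$. Since $\lambda_l(x)$ is a root of unity, it remains a chain when each $(z^2, \lambda_l-\lambda_l(x))$ is replaced by $(z^d, \lambda_l)$.

Consider the polarized family $\Phi=(z^d, \dots, z^d, f, \dots, f)$ on $X\times(\PP^1)^{2d-2}$, and its section $\sigma=(\lambda_1, \dots, \lambda_k, c_{k+1}, \dots, c_{2d-2})$, whose fibrewise canonical height is $h_{\mathrm{cusp}}$. By Lemma~\ref{lem:degree} with $T=d^m$, some $r$ of the coordinates of $\Phi^m(\sigma)$ define a map $X\to(\PP^1)^r$ of degree $\gg d^{mr}$. Hence
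\[\lim_{m\to\infty}d^{-mr}\bigl(\Phi^m(\sigma)^*\mathcal{O}(1, \dots, 1)\bigr)^r>0,\]
each intersection number being computed on a projective model to which the map extends. This says that $\sigma(X)$ is non-degenerate in the sense of~\cite[Section~6.2]{yz}. On a non-degenerate subvariety, the Galois orbits of a generic sequence of points of canonical height tending to zero equidistribute with respect to the top power of the Green current, normalized to have mass one~\cite[Theorem~6.2.3]{yz}. Here that top power is $\mu$.

By (2) such a sequence exists. Along it $h(\lambda_j)\to 0$, so for each $\eta>0$ the proportion of conjugates with $\bigl|\log|\lambda_j|\bigr|>\eta$ tends to zero. This proves the last assertion.
\end{proof}

The next lemma shows that the restriction on the support of $\mu$ has to come from the multipliers, and cannot come from the critical points.

\begin{Lemma}\label{lem:support}
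Let $c_1, \dots, c_m$ be marked critical points of a holomorphic family over a complex manifold $S$ of dimension $m\geq 1$, and let $\psi:S\to\CC$ be a holomorphic submersion. If $T_1\wedge\cdots\wedge T_m$ is supported on $\{|\psi|=1\}$, then it is zero.
\end{Lemma}

\begin{proof}
The $c_i$ \emph{fall transversely onto repelling cycles} at $t_0$ if there are repelling periodic points $z_i(t)$ and integers $p_i$ such that, in local coordinates, the functions $\chi_i(t)=f_t^{p_i}(c_i(t))-z_i(t)$ vanish at $t_0$ with independent differentials. By Buff and Epstein~\cite{be} and Dujardin~\cite{dujardin}, the support of $T_1\wedge\cdots\wedge T_m$ is the closure of the set of such parameters.

Suppose that there is such a parameter $t_0$. The tangent lines at $t_0$ to the $m$ curves $\{\chi_l=0\text{ for all }l\neq i\}$ span the tangent space. So for some $i$, the function $\psi$ is a local coordinate on the $i$th curve. Take a small disc $\Omega$ about $t_0$ in that curve, which $\{|\psi|=1\}$ separates into two connected pieces $\Omega^+$ and $\Omega^-$. Wherever $c_i$ falls transversely onto a repelling cycle in the family over $\Omega$, all $m$ points do so in the family over $S$. Applying the description of the support to both families, we see that the activity locus of $c_i$ in $\Omega$ contains $t_0$ and lies in $\{|\psi|=1\}$. So the iterates of $c_i$ form a normal family on $\Omega^+\cup\Omega^-$. Let $g$ be a limit of a subsequence.

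If $c_i$ is periodic of exact period $q$ at some point of $\Omega$, then nearby its orbit converges to an attracting cycle of exact period $q$. So $g(t)$ has exact period $q$ on an open subset of $\Omega^+$ or of $\Omega^-$, and then $f_t^q(g(t))=g(t)$ throughout that piece. It follows that at most two values of $q$ occur.

On the other hand, parameters at which $c_i$ is periodic accumulate at $t_0$. Otherwise, after a ramified base change, the iterates of $c_i$ would omit three distinct holomorphically moving iterated preimages of $c_i$ near $t_0$, and would be normal there by Montel's theorem. Since only finitely many periods occur, $c_i$ is periodic at $t_0$. This is impossible for a critical point which falls onto a repelling cycle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cusp}]
The cusps form a countable union of subvarieties defined over $\Qbar$, so (1) implies (2). The equidistribution statement was proved in Lemma~\ref{lem:equi}.

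Assume (2). By Lemma~\ref{lem:equi}, $Y$ is a torsion coset. In particular some member of the family has a parabolic cycle, so the generic fibre is not PCF. If $s=0$, then $\rho\leq r=e$ by (JX2). Suppose that $s\geq 1$ and $\rho>e$, and choose a set $I$ of $e+1$ indices $i>k$ such that $(c_i)_{i\in I}$ has a Zariski dense orbit on the generic fibre. For $y\in\CC^{s-1}$, let $X_y$ be the fibre of $(\lambda_1, \dots, \lambda_{s-1})$, which is empty or smooth of dimension $e+1$. The measure $\mu$ dominates
\[\bigwedge_{j<s}dd^c\log^+|\lambda_j|\wedge\bigwedge_{i\in I}T_i=\int\bigwedge_{i\in I}\bigl(T_i|_{X_y}\bigr)\,dy,\]
where $dy$ is Haar measure on the unit torus. By Lemma~\ref{lem:equi}, for almost every $y$ the measure $\bigwedge_{i\in I}T_i|_{X_y}$ is supported on $\{|\lambda_s|=1\}$, and so it vanishes by Lemma~\ref{lem:support}.

Choose such a $y$ whose coordinates are algebraically independent over $\Qbar$. Then $X_y$ is non-empty. A component $S$ of $X_y$ lies in no proper subvariety of $X$ defined over $\Qbar$, since the fibre over $y$ of such a subvariety has dimension at most $e$. In particular $S$ lies in no $Z_{I, D}$, so the orbit of $(c_i)_{i\in I}$ is still Zariski dense over the generic point of $S$. By (JX1), $\bigwedge_{i\in I}T_i$ is nonzero on $S$. This contradiction proves (3).

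Finally, assume (3), and let $U\subseteq X$ be a dense open subset. Then $\lambda(U)$ contains a torsion point. Let $S$ be a component of the fibre over it in $U$, so that $S$ is smooth of dimension $e$. Over $S$, the orbit closure of $(c_i)_{i>k}$ has dimension at most $\rho\leq e$. So there is a point of $S$ at which all of these critical points are preperiodic, trivially if $e=0$ and by (JX2) otherwise. This point is a cusp in $U$, which proves (1).
\end{proof}

\begin{Remark}
If $X$ dominates $\M_d$, then a single cusp forces the cusps to be Zariski dense. Indeed, the chain in the proof of Lemma~\ref{lem:equi} requires only one point with $\lambda(x)$ torsion. It has length $2d-2$, and no marked family can occur in a chain twice, so it uses all $k$ multipliers. These are algebraically independent by Lemma~\ref{lem:degree}. Hence $Y=\Gm^k$, and (3) holds.
\end{Remark}

\end{document}
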